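\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\def\mc{\mathcal}
\def\mb{\mathbb}
\def\wh{\widehat}
\def\Res{\operatorname{Res}}
\def\fC{\mathfrak{C}}
\def\fp{\mathfrak{p}}

\begin{document}

\title[An equicharacteristic Euler characteristic formula]
{An equicharacteristic Euler characteristic formula on generic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miller, extending work of Pink, gave a lower bound for the Euler
characteristic of a $p$-torsion \'etale sheaf on a curve of
characteristic $p$, and suggested that equality holds generically.
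We sharpen the bound, in part by a parity term for symplectic sheaves.
We then prove that the new bound is an equality for every generic sheaf,
provided the genus is large in terms of the rank. The required genus does
not depend on $p$, the coefficient field, the monodromy group, or the
ramification, which may be wild.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of paper}

Let $Y$ be a smooth projective curve of genus $g$ over an algebraically
closed field $k$ of characteristic $p$, and let $q=p^r$. Our subject is
the Euler characteristic of a constructible $\mb{F}_q$-sheaf $N$ on $Y$.
Let $n$ be the generic rank of $N$.

For coefficients prime to $p$, the Grothendieck--Ogg--Shafarevich formula
computes Euler characteristics from the genus and local data. For
$\mb{F}_q$-coefficients no such formula can hold on all curves, because
the $p$-rank of a curve varies in families. R.~Pink \cite{pink} proposed
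looking for a lower bound, and proved one under restrictions on the
ramification. C.~Miller \cite{miller} removed the restrictions. He showed
that if all sections of $N$ have open support, then
\begin{equation}\label{millerbound}
\chi(Y,N)\geq(1-g)n-\sum_{y\in Y(k)}\fC(N_{(y)}),
\end{equation}
where $\fC$ is his minimal root index. He asked when equality holds, and
suggested that it does so generically in some sense.

We prove a sharper inequality and show that it gives the exact generic
value. Choose a nonempty finite set $S$ such that $N$ is lisse on
$U=Y\smallsetminus S$. Enlarging $\mb{F}_q$ does not change $\chi(Y,N)$,
so we may assume that the composition factors $V$ of $N|_U$ are
absolutely irreducible. Let $V_y$ be the local Galois representation at
$y\in S$, and let $\fC_i(V_y)$ be the minimal root index of its $i$th
Frobenius conjugate, extended by zero. In subsection~\ref{paritysub} we
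define $\varepsilon(V)\in\{0,1\}$. This number is zero unless $V$ is
symplectic, and in that case it is computed from the $V_y$.

\begin{theorem}\label{mainthm}
For every $Y$ and every constructible $\mb{F}_q$-sheaf $N$,
\begin{equation}\label{mainformula}
\chi(Y,N)\geq(1-g)n+\sum_{y\in S}\dim N_y
-\sum_V\Bigl(\min_i\sum_{y\in S}\fC_i(V_y)-\varepsilon(V)\Bigr),
\end{equation}
where $V$ runs over the composition factors of $N|_U$, with multiplicity.
When \eqref{millerbound} applies, its right side is at most that of
\eqref{mainformula}.

There is a number $g_0(n)$, depending on $n$ alone, such that
\eqref{mainformula} is an equality whenever $g\geq g_0(n)$ and $(Y,S,N)$
is generic.
\end{theorem}

For a tame sheaf, ``generic'' means only that $(Y,S)$ is the generic
pointed curve. For a wild sheaf, the formal coordinates in which the
local monodromy is written must be generic too
(Definition~\ref{genericdef}). Every sheaf can be deformed, along with
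its curve, to a generic one with the same monodromy group and local
representations (Proposition~\ref{deform}). So for $g\geq g_0(n)$ the
bound \eqref{mainformula} is attained by a deformation of any given
sheaf, and it cannot be improved. In contrast, \eqref{millerbound} can be
strict generically, even for irreducible $\mb{F}_p$-sheaves
(Example~\ref{parityex}).

The closest earlier results on equality concern characters. Abelian
\'etale covers of the generic curve are ordinary by Nakajima
\cite{nakajima} and Zhang \cite{zhang}. Bouw \cite{bouw} bounded the
$p$-rank of tame abelian covers by a minimum over Frobenius conjugates,
an idea which we borrow, and showed that the bound is attained in genus
zero for large $p$. Blache \cite{blache} has treated genus zero for all
$p$. Pink \cite{pink} obtained an equality on the assumption that a
suitable Galois cover is ordinary. Some condition on $g$ and $n$ is
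necessary, since Raynaud \cite{raynaud2} showed that the generic curve of
any genus $g\geq2$ has non-ordinary \'etale covers.

The inequality is proved in Section~\ref{latticesec}, and the rest of the
paper is devoted to equality. The method is to differentiate, with
respect to the moduli of the curve, a cohomology class killed by
Frobenius. Section~\ref{genericsec} constructs the derivations and proves
a stability theorem, modelled on work of Biswas--Heu--Hurtubise
\cite{bhh} and Landesman--Litt \cite{ll} over $\mb{C}$.
Section~\ref{ranksec} studies functions on $Y\times Y$ that obey a weak
form of the classical Schiffer--Rauch formula for the variation of the
Bergman kernel (see \cite{fay}). Section~\ref{cohsec} uses both to show
that an unexpected class forces a symplectic form on $V$, and ends with
examples.

\subsection{Further directions}

Section~\ref{ranksec} uses an ultraproduct, so our proof gives no explicit
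value for $g_0(n)$. The related monodromy theorem of
Landesman--Litt--Sawin \cite{lls} over $\mb{C}$ suggests that a polynomial
in $n$ might suffice. We do not determine the generic value of
$\chi(Y,N)$ for $g<g_0(n)$.

\subsection{Notation and conventions}

Curves are connected. We write $j\colon U\to Y$ for the inclusion, $F$ for
absolute Frobenius, $\Omega$ for the canonical sheaf, and $C$ for the
Cartier operator. A hat denotes completion along $S$, or at a point if
one is named. ``Almost all'' means all but finitely many.

A vector bundle is strongly semistable if all its Frobenius pullbacks are
semistable. We use two facts about this notion. Tensor products of
strongly semistable bundles are strongly semistable
\cite[Theorem 3.23]{rr}. Every bundle has a Frobenius pullback whose
Harder--Narasimhan quotients are strongly semistable
\cite[Theorem 2.7]{langer}.

\section{Frobenius lattices}\label{latticesec}

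In this section $Y$ is arbitrary and $V$ is a lisse $\mb{F}_q$-sheaf of
rank $n$ on $U$. Following \cite{pink} and \cite{miller}, we compare
$j_!V$ with coherent sheaves.

\subsection{The lattices $E_i$}

For $i\in\mb{Z}$ let $V_i=V\otimes k$, the product being taken along
$c\mapsto c^{p^i}$. Let $\mc{V}_i$ be the generic fiber of the vector
bundle $V_i\otimes_k\mc{O}_U$. It has a connection $\nabla=1\otimes d$.
The $p$th power map gives $\phi\colon\mc{V}_i\to\mc{V}_{i+1}$, which has
image $\ker\nabla$ and identifies $F^*\mc{V}_i$ with $\mc{V}_{i+1}$.

A $k(Y)$-subspace of $\mc{V}_i$ is \emph{horizontal} if it is stable under
$\nabla$, or equivalently if it has the form $F^*\mc{F}$. It is
\emph{invariant} if it comes from a subrepresentation of $V_i$. A
\emph{lattice} in $\mc{V}_i$ is an extension of $V_i\otimes\mc{O}_U$ to a
vector bundle on $Y$.

Let $E_i$ be the lattice whose sections near $y\in S$ are those with
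coordinates of positive valuation in a basis of $V$. (The coordinates lie
in an extension of the local field, and a uniformizer of $Y$ has
valuation $1$.) Let $\fC_i(V_y)$ be the valuation of the determinant of a
basis of $\wh E_{i,y}$ in these coordinates. A global section of $E_i$
has constant coordinates on a cover trivializing $V$, so $H^0(E_i)=0$.
Therefore
\begin{equation}\label{hi}
h_i:=\dim H^1(E_i)=n(g-1)+\sum_{y\in S}\fC_i(V_y).
\end{equation}

Since $E_i=\phi^{-1}(E_{i+1})$, the quotient $\mc{B}_i=F_*E_{i+1}/E_i$ is
a vector bundle. We identify it with the sheaf of exact forms
$\nabla E_{i+1}$, as in \cite{raynaud1}. We have
\begin{equation}\label{kerphi}
H^0(\mc{B}_i)=\ker\bigl(\phi\colon H^1(E_i)\to H^1(E_{i+1})\bigr).
\end{equation}
By duality, $C\colon F_*(E_{i+1}^\vee\otimes\Omega)\to
E_i^\vee\otimes\Omega$ is surjective. Its kernel $\mc{K}_i$, the sheaf of
exact forms in $E_{i+1}^\vee\otimes\Omega$, is the Serre dual of
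$\mc{B}_i$. Locally the two are annihilators of each other for the
pairing $(\nabla\alpha,\beta)\mapsto\Res\langle\alpha,\beta\rangle$ on
exact forms. Also
\begin{equation}\label{chiK}
\chi(\mc{K}_i)=-\chi(\mc{B}_i)=h_{i+1}-h_i.
\end{equation}

\subsection{A parity invariant}\label{paritysub}

Suppose that $V$ carries a symplectic form $\omega$, and use it to
identify $V$ with $V^\vee$. For $y\in Y(k)$, the space
$\nabla\wh{\mc{V}}_{i+1,y}$ has the symmetric bilinear form
\[
(\nabla\alpha,\nabla\alpha')=\Res_y\omega(\alpha,\nabla\alpha').
\]
This is the polarization of a quadratic form $Q_y$. For odd $p$ take
$Q_y(a)=(a,a)/2$. For $p=2$, choose $t$ with $dt\neq0$. Every exact form
is then $\phi(v)\,dt$ for a unique $v$, and we put
\[
Q_y(\phi(v)\,dt)=\bigl(\Res_y\,t\,\omega(v,\nabla v)\bigr)^2.
\]
The polarization of this form and the bilinear form above are both
$(\Res_y\omega(v,v')\,dt)^2$. If $t=f^2t_1+h^2$, then using $t_1$ in place
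of $t$ changes the differential by $h^2\omega(v,\nabla v)$. This is exact,
because $\omega(v,\nabla v)=d(v_1v_2+v_3v_4+\cdots)$ in a symplectic basis
of $V$. So $Q_y$ is independent of $t$. For every $p$, the residue theorem
gives $\sum_yQ_y(a)=0$ for rational exact forms $a$.

Call a subspace \emph{Lagrangian} if it equals its orthogonal and $Q_y$
vanishes on it. For commensurable Lagrangians put
$\delta(L,L')=\dim L/(L\cap L')$. The Lagrangians in a finite-dimensional
quadratic space fall into two families, whence
\begin{equation}\label{triple}
\delta(L,L'')\equiv\delta(L,L')+\delta(L',L'')\pmod 2.
\end{equation}
A symplectic basis $e$ of $\wh{\mc{V}}_{i-1,y}$ gives a Lagrangian
$L_e=\bigoplus_l\phi^2(e_l)\,d\wh{\mc{O}}_y$. For two such bases,
$\delta(L_e,L_{e'})$ is $p(p-1)$ times the corresponding length for the
$\wh{\mc{O}}_y$-modules they span. In particular it is even.

\begin{definition}
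We call $V_y$ \emph{$i$-balanced} if $\wh{\mc{B}}_{i,y}$ is Lagrangian,
and then we put $w_i(V_y)=\delta(\wh{\mc{B}}_{i,y},L_e)\bmod 2$.

For absolutely irreducible $V$, put $\varepsilon(V)=1$ if $V$ is
symplectic and there is an $i$ such that $h_i$ is minimal, every $V_y$ is
$i$-balanced, and $\sum_{y\in S}w_i(V_y)$ is odd. Otherwise put
$\varepsilon(V)=0$.
\end{definition}

If $V_y$ is unramified, then $\wh{\mc{B}}_{i,y}$ is one of the $L_e$, so
$w_i(V_y)=0$. The next proof is Mumford's argument \cite{mumford}.

\begin{proposition}\label{parity}
If every $V_y$ is $i$-balanced, then
$h^0(\mc{B}_i)\equiv\sum_yw_i(V_y)\pmod 2$.
\end{proposition}

\begin{proof}
Choose a symplectic basis $e$ of $\mc{V}_{i-1}$ and put
$\mc{B}'=\bigoplus_l\phi^2(e_l)\,d\mc{O}_Y$. Since $n$ is even, so is
$h^0(\mc{B}')$. The finite-dimensional quadratic space
$(\mc{B}_i+\mc{B}')/(\mc{B}_i\cap\mc{B}')$ is the direct sum of the
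Lagrangians $L,L'$ given by $\mc{B}_i,\mc{B}'$. Their dimension $d$ is
congruent to $\sum_yw_i(V_y)$. The image $L''$ of $H^0(\mc{B}_i+\mc{B}')$
is totally singular. Since $\mc{B}_i\cap\mc{B}'$ is the Serre dual of
$\mc{B}_i+\mc{B}'$, the dimension of $L''$ is $\chi(\mc{B}_i+\mc{B}')=d$.
So $L''$ is Lagrangian, and \eqref{triple} gives
\[
h^0(\mc{B}_i)-h^0(\mc{B}')=\dim(L''\cap L)-\dim(L''\cap L')\equiv d.
\qedhere
\]
\end{proof}

\subsection{The lower bound}\label{boundsub}

By Hensel's lemma, $1-\phi^r$ is bijective on the \'etale stalks of $E_i$
at $S$. So it is a surjective endomorphism of the \'etale sheaf $E_i$,
with kernel $j_!V$. It is also surjective on the finite-dimensional space
$H^1(E_i)$. It follows that $-\chi(Y,j_!V)$ is the \emph{stable rank} of
$\phi$, that is, the rank of $\phi^e$ on $H^1(E_i)$ for large $e$. This
holds for every $i$. With \eqref{kerphi} and Proposition~\ref{parity} we
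get, for absolutely irreducible $V$,
\begin{equation}\label{irredbound}
-\chi(Y,j_!V)\leq\min_ih_i-\varepsilon(V).
\end{equation}
Inequality \eqref{mainformula} follows from \eqref{hi},
\eqref{irredbound} and the identity
\begin{equation}\label{additive}
\chi(Y,N)=\sum_{y\in S}\dim N_y+\sum_V\chi(Y,j_!V).
\end{equation}

We now compare the two bounds. By \cite{miller}, the right side of
\eqref{millerbound} is $\chi(E)$, where $E$ is the dual of the minimal
root. This is a $\phi^r$-stable lattice for $N|_U$ with
$\ker(1-\phi^r)=N$. Let $E'\subseteq E$ consist of the sections whose
coordinates have positive valuation along $S$. Then $\phi^r$ is injective
on $E_y/E'_y$, and $1-\phi^r$ is bijective on $\wh E'_y$. So $E_y/E'_y$
has dimension $\dim N_y$. A composition series of $N|_U$ filters $E'$,
with quotients contained in the lattices $E_0$ of the factors. Hence
$\chi(E)\leq\sum_y\dim N_y-\sum_Vh_0(V)$, which proves the comparison in
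Theorem~\ref{mainthm}. For $N=j_!V$ we have $E=E'\subseteq E_0$, and
$E_0^\vee$ is a root, so $E=E_0$. Thus $\fC_0(V_y)$ is indeed the minimal
root index.

\section{Generic sheaves}\label{genericsec}

From now on $g\geq3$. Genericity will be used only through a supply of
derivations of the function field.

\subsection{Deformation to a generic sheaf}

Let $\mc{M}_m$ be the stack of genus $g$ curves with disjoint embeddings
of $\operatorname{Spec}\mb{Z}[t]/(t^m)$ indexed by $S$. Over an
algebraically closed field it is smooth and irreducible, with tangent
space $H^1(Y,\Omega^{-1}(-mS))$. The maps $\mc{M}_{m+1}\to\mc{M}_m$ are
smooth.

\begin{definition}\label{genericdef}
The triple $(Y,S,N)$ is \emph{generic} if there are an algebraically
closed subfield $k_0\subset k$ and formal uniformizers $t_y$, $y\in S$,
such that
\begin{enumerate}
\item $(Y,(t_y))$ lies over the generic point of $\mc{M}_m\otimes k_0$ for
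every $m$, and
\item the local representation of $N|_U$ at each $y\in S$ is pulled back
from $k_0((t_y))$.
\end{enumerate}
\end{definition}

This depends only on $N|_U$, and passes to subquotients and duals.
Condition (2) is automatic for tame sheaves.

\begin{proposition}\label{deform}
Every $(Y,S,N)$ over $k_0$ deforms over $k_0[[s]]$ to a triple whose
geometric generic fiber is generic, with the same monodromy group, local
representations and stalks.
\end{proposition}

\begin{proof}
This is standard formal patching (compare \cite{hs}). Choose uniformizers
$t_y$. The tower $(\mc{M}_m)$ is smooth and $k_0((s))$ has infinite
transcendence degree, so $(Y,(t_y))$ has a deformation over $k_0[[s]]$
satisfying (1). Modulo each power of $s$, the Galois cover of $U$ defined
by $N|_U$ deforms uniquely. By uniqueness, over the punctured disc at $y$
it is the constant deformation in the coordinate $t_y$. Glue it to the
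constant deformation of the ramified cover of the disc. Grothendieck's
existence theorem gives a Galois cover which is smooth and proper over
$k_0[[s]]$, and so has geometrically connected fibers. This deforms
$N|_U$, and we keep the maps from the $N_y$ to the inertia invariants.
\end{proof}

\subsection{Schiffer derivations}

Assume that $(Y,S,V)$ is generic. Take the union of the function fields of
the $\mc{M}_m\otimes k_0$, adjoin a transcendence basis of $k$ over it,
and let $\kappa\subset k$ be the separable closure of the result. Then
$k/\kappa$ is purely inseparable, so $Y$, the $t_y$, the sheaf $V$ and the
isomorphisms in (2) are all defined over $\kappa$. Since $\kappa$ is
separable over the function field of $\mc{M}_m\otimes k_0$, the
Kodaira--Spencer map
\begin{equation}\label{KS}
\operatorname{Der}(\kappa)\to H^1(Y_\kappa,\Omega^{-1}(-mS))
\end{equation}
is surjective for all $m$. Put $K=\kappa(Y)$, fix $t\in K$ with $dt\neq0$,
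and write $\dot f=df/dt$.

A derivation $\xi$ of $K$ is \emph{admissible of order $m$} if it
preserves $\kappa$ and $\xi t_y\equiv0\pmod{t_y^m}$ for $y\in S$. It is
\emph{regular} at a point if it preserves the local ring. It acts on the
$\kappa$-rational elements of $\mc{V}_i$ through their coordinates, and on
forms by $\xi(f\,dh)=\xi f\,dh+f\,d(\xi h)$.

By (2), the space $\wh{\mc{V}}_i=\bigoplus_{y\in S}\wh{\mc{V}}_{i,y}$ is a
completed scalar extension from $k_0$. Call a $k$-subspace \emph{constant}
if it lies between the completions of two lattices and is defined over
$k_0$. Call a lattice constant if its completion is; the $E_i$ are
examples. At $y\in S$ an admissible derivation has the form
\begin{equation}\label{localxi}
\xi=\xi_0+(\xi t_y)\,d/dt_y,
\end{equation}
where $\xi_0$ acts on coefficients and kills everything defined over
$k_0$. So admissible derivations of large order preserve any given
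constant subspace, and its annihilator under the residue pairing. In each
argument we take the order large enough for the finitely many subspaces
involved.

\begin{lemma}\label{schiffer}
For each $m$ there are admissible derivations $\partial_z$ of order $m$,
indexed by almost all $z\in U(\kappa)$, with the following properties.
\begin{enumerate}
\item $\partial_z$ is regular on $U\smallsetminus\{z\}$, and
$\partial_z-(t-t(z))^{-1}d/dt$ is regular at $z$.
\item For $f\in K$, the function $(\partial_zf)(x)$ is rational in
$(x,z)$. Its poles lie on the diagonal and on fibers of the projections,
and it differs from $\dot f(x)/(t(x)-t(z))$ by a function with no pole
along the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $U$, an admissible derivation is a regular derivation plus
a rational vector field. So it has polar parts, and their class in
$H^1(\Omega^{-1}(-mS))$ is, up to sign, its Kodaira--Spencer class. Every
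derivation of $\kappa$ has an admissible extension. By \eqref{KS} there
are admissible $\xi_l$ whose polar parts give a basis of this $H^1$. Let
$z$ be the generic point, and write the class of $(t-t(z))^{-1}d/dt$ at
$z$ in this basis, with coefficients $e_l(z)$. Then there is a rational
function $\eta(x,z)$ such that
\[
\partial_z=\eta(\cdot,z)\,d/dt+\sum_le_l(z)\,\xi_l
\]
is admissible and satisfies (1). Specializing $z$ gives the lemma.
\end{proof}

Put $c_z=d(\partial_zt)/dt$, so that
$\partial_z(b\,dt)=(\partial_zb+c_zb)\,dt$. If $b$ is regular at $z$, the
polar part of this form at $z$ is
\begin{equation}\label{polar}
-b(z)\,(t-t(z))^{-2}dt.
\end{equation}
The same holds for vector-valued forms written in a horizontal basis.

\subsection{Stability of constant lattices}

For a lattice $L$ in $\mc{V}_i$ and a subspace $\mc{F}\subseteq\mc{V}_i$,
put
\[
\tau(\mc{F})=\dim\mc{F}\cdot\deg L-n\deg(L\cap\mc{F}).
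\]

\begin{proposition}\label{stable}
Given $n$ and $c$, the following holds for all sufficiently large $g$.
Let $(Y,S,V)$ be generic of rank $n$, and let $L$ be a constant lattice in
$\mc{V}_i$.
\begin{enumerate}
\item If $L$ is strongly semistable and $\mc{F}$ is not invariant, then
$\tau(\mc{F})\geq c$.
\item If $V$ is absolutely irreducible, then $L$ is strongly semistable.
\end{enumerate}
\end{proposition}

\begin{proof}
Frobenius pullbacks of $L$ are constant. So in both parts we may assume
that the Harder--Narasimhan quotients of $L$ are strongly semistable. Let
$s$ be the difference between their extreme slopes.

Let $\mc{F}$ be a subspace which is not invariant. A subspace that
descends along every power of $F$ has constant Pl\"ucker coordinates in a
basis of $V$, and so is invariant. Hence $\mc{F}=F^{e*}\mc{F}_0$ with
$e\geq0$ and $\mc{F}_0\subset\mc{V}_{i-e}$ not horizontal. The bundle
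$\mc{H}=\mc{H}om(L\cap\mc{F},L/(L\cap\mc{F}))$ has degree $\tau(\mc{F})$.
Let $\mc{H}_0$ be the bundle of maps
$\sigma\colon\mc{F}_0\to\mc{V}_{i-e}/\mc{F}_0$ with
$F^{e*}\sigma\in\mc{H}$, and put $h=h^0(\mc{H}_0)$. Every quotient of
$\mc{H}$ is a quotient of $\mc{E}nd(L)$, and so has slope at least $-s$.
Since $F^{e*}\mc{H}_0\subseteq\mc{H}$, every subsheaf of $\mc{H}_0$ has
degree at most
\[
d:=p^{-e}\bigl(\tau(\mc{F})+n^2s\bigr).
\]
Applying this to the subsheaf generated by global sections gives
$h\leq d+n^2$.

Let $\kappa'/\kappa$ be the smallest extension over which $\mc{F}_0$ is
defined. It is finite and purely inseparable. An admissible derivation
$\xi$ of $K\otimes\kappa'$ induces a linear map
$\sigma_\xi\colon\mc{F}_0\to\mc{V}_{i-e}/\mc{F}_0$. This is a section of
$\mc{H}_0$ at the points of $U$ where $\xi$ is regular. If the order is
large, it is also a section at $y\in S$. Indeed, only the term $\xi_0$ of
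\eqref{localxi} needs attention, and $F^{e*}\sigma_{\xi_0}$ is the map
induced on $\mc{F}$ by the derivation $a^{p^e}\mapsto(\xi_0a)^{p^e}$ of
the coefficient field $\kappa'^{p^e}$. That derivation preserves the
constant lattice $L$.

By the minimality of $\kappa'$, the map $\xi\mapsto\sigma_\xi$ embeds
$\operatorname{Der}(\kappa'/\kappa)$ in $H^0(\mc{H}_0)$. So $\kappa'$ has
a presentation over $\kappa$ with at most $h$ generators and as many
relations. A derivation $\kappa\to\kappa'$ therefore extends to $\kappa'$
once it satisfies at most $h$ linear conditions. Consequently there is a
set $Z$ of at most $h$ points such that, for almost all $z$, some
$\kappa'$-linear combination $\partial_z+\sum_{z'\in Z}a_{z'}\partial_{z'}$
extends to $K\otimes\kappa'$. We obtain sections $\sigma_z$ of
$\mc{H}_0(Z+z)$. Since $\mc{F}_0$ is not horizontal, $\sigma_z$ really has
a pole at $z$, for almost all $z$.

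Let $\mc{H}_1\subseteq\mc{H}_0$ be the subbundle spanned generically by
the $\sigma_z$, and let $\sigma_{z_1},\dots,\sigma_{z_l}$ be a basis of
its generic fiber. Put $\mc{L}=(\det\mc{H}_1)(lZ+z_1+\dots+z_l)$. For
almost all $z$, replacing a suitable factor of
$\sigma_{z_1}\wedge\dots\wedge\sigma_{z_l}$ by $\sigma_z$ shows that
$h^0(\mc{L}(z))>h^0(\mc{L})$. Thus the sections of
$\Omega\otimes\mc{L}^{-1}$ vanish at infinitely many points. So
$H^1(\mc{L})=0$ and $\deg\mc{L}\geq g-1$. Therefore
\begin{equation}\label{genusbound}
g-1\leq d+n^2(h+1)\leq d+n^2(d+n^2+1).
\end{equation}
If $s=0$, this proves (1).

For (2), suppose that $s>0$. No proper step $\mc{F}$ of the
Harder--Narasimhan filtration is invariant. For such a step
$H^0(\mc{H})=0$, so $h=0$ and $Z$ is empty. The nonzero section
$F^{e*}\sigma_z$ of $\mc{H}(p^ez)$ shows that the slope drops by at most
$p^e$ at this step. Take the step with the largest $e$. Then $s\leq np^e$
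and $\tau(\mc{F})<0$, so $d\leq n^3$. For large $g$ this contradicts
\eqref{genusbound}.
\end{proof}

Applying (1) to the line spanned by $(1,f)$ in $\mc{O}_Y^2$ shows that the
gonality of a generic curve tends to infinity with $g$, uniformly in $p$.

For $\mc{F}\subseteq\mc{V}_i^\vee$, let
$\mc{K}_i(\mc{F})\subseteq\mc{K}_i$ consist of the forms with values in
$F^*\mc{F}$.

\begin{corollary}\label{slack}
Given $n$ and $c$, let $g$ be sufficiently large. If $V$ is generic and
absolutely irreducible, and $\dim\mc{F}=m$ with $0<m<n$, then
\[
\chi(\mc{K}_i(\mc{F}))\leq\frac mn(h_{i+1}-h_i)-c.
\]
\end{corollary}

\begin{proof}
Over $U$ we have $\mc{K}_i=E_i^\vee\otimes(F_*\mc{O}/\mc{O})$. The bundle
$F_*\mc{O}/\mc{O}$ has rank $p-1$ and Euler characteristic zero. At
$y\in S$ its basis $t_y^l\,dt_y$, $0\leq l\leq p-2$, gives a filtration of
$\wh{\mc{K}}_{i,y}$. The quotients define constant lattices
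$L_0,\dots,L_{p-2}$ in $\mc{V}_i^\vee$. The induced filtration of the
completion of $\mc{K}_i(\mc{F})$ has quotients contained in the
completions of the $L_l\cap\mc{F}$. Comparing lengths along $S$ with
$(E_i^\vee\cap\mc{F})\otimes(F_*\mc{O}/\mc{O})$, we find
\[
\chi(\mc{K}_i(\mc{F}))\leq\sum_l\deg(L_l\cap\mc{F}),
\]
with equality for $\mc{F}=\mc{V}_i^\vee$. Now apply
Proposition~\ref{stable} to each $L_l$, and use \eqref{chiK}.
\end{proof}

\section{Functions of bounded rank}\label{ranksec}

No sheaf appears in this section. We use only a curve $Y$ over a separably
closed field $\kappa$, its function field $K$, and derivations
$\partial_z$ which preserve $\kappa$ and satisfy Lemma~\ref{schiffer}(2).
They act on $K\otimes_\kappa K$ by the Leibniz rule, and hence on
$\kappa(Y\times Y)$.

\subsection{An almost invariant subspace}

The \emph{rank} of $\Phi\in\kappa(Y\times Y)$ is the least number of terms
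in an expression $\Phi=\sum f_l(x)h_l(y)$, or infinity if there is none. A
function of finite rank has no pole along the diagonal. The rank is at
most $\rho$ if and only if the functions $\Phi(\cdot,z)$, for almost all
$z\in Y(\kappa)$, lie in one $\kappa$-space of dimension $\rho$. (To
recover the $h_l$, evaluate at $\rho$ suitable values of $x$.) For a
matrix $G$ over $\kappa(Y\times Y)$, and a row $w$ and a column $v$ over
$K$, we write $wGv$ for $w(x)G(x,y)v(y)$.

\begin{proposition}\label{almostinv}
For every $\rho$ there is a $\rho'$ with the following property. Suppose
that $Y$ has geometric gonality at least $\rho'$. Let $G$ be a square
matrix of size $m\leq\rho$, let $u$ be a column, and let $w_0$ be a row.
Assume that, for almost all $z$,
\begin{enumerate}
\item the entries of $\partial_zG+(c_z(x)+c_z(y))G$ have rank at most
$\rho$;
\item the vectors $\partial_zu+c_zu-G(\cdot,z)u(z)$ lie in one
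$\kappa$-space of dimension $\rho$;
\item $w_0Gu$ has rank at most $\rho$.
\end{enumerate}
Then there is a $K$-subspace $\mc{X}\subseteq K^m$ containing $u$ such
that $wGv$ has rank at most $\rho'$ for all $v\in\mc{X}$ and all
$w\in\mc{X}^\perp+Kw_0$.
\end{proposition}

Suppose that this fails for some $\rho$. Take a counterexample for each
$\rho'$, and form their ultraproduct over a nonprincipal ultrafilter. The
characteristics may vary. We say that a statement holds \emph{termwise} if
it holds for a set of indices in the ultrafilter.

Let $\mathbf{k}$ and $\mathbf{K}$ be the ultraproducts of the fields
$\kappa$ and $K$. The extension $\mathbf{K}/\mathbf{k}$ is separable,
because linear disjointness passes to ultraproducts. The ring
$A=\mathbf{K}\otimes_{\mathbf{k}}\mathbf{K}$ embeds in the ultraproduct of
the fields $\kappa(Y\times Y)$ as the set of sequences of bounded rank.
Now $z$ denotes a sequence of points, each avoiding the relevant finite
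set. Put $\tilde c_z=c_z\otimes1+1\otimes c_z$. Then $\partial_z$
preserves $A$, and $\partial_zG+\tilde c_zG$ has entries in $A$.

Let $P$ be the $A$-module generated by $1$ and the entries of $G$. We
prove the following lemma in the next subsection.

\begin{lemma}\label{torsionfree}
There is an $A$-linear map $\Psi\colon P\to A^l$, for some $l$, with
kernel $A$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{almostinv}]
Define $\mathbf{K}$-spaces
\[
\mc{Y}=\{w:wGu\in A\},\qquad
\mc{X}=\{v:wGv\in A\text{ for all }w\in\mc{Y}\}.
\]
Then $w_0\in\mc{Y}$ and $u\in\mc{X}$. We show that
$\mc{X}^\perp\subseteq\mc{Y}$. This gives the conclusion termwise with a
fixed $\rho'$, which is a contradiction.

Let $w_1,\dots,w_e$ be a basis of $\mc{Y}$, and put
$u_z=\partial_zu+c_zu$. Applying $\partial_z$ to $w_\nu Gu\in A$ gives
\begin{equation}\label{leftright}
\Psi(w_\nu Gu_z)=-\Psi\bigl((\partial_zw_\nu)Gu\bigr).
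\end{equation}
By $A$-linearity there is a finite-dimensional $\mathbf{k}$-space
$H\subset\mathbf{K}$ such that $\Psi(w_\nu Gv)\in(H\otimes\mathbf{K})^l$
for every column $v$, and $\Psi(wGu)\in(\mathbf{K}\otimes H)^l$ for every
row $w$. So both sides of \eqref{leftright} lie in the finite-dimensional
space $(H\otimes H)^l$. The map $v\mapsto(\Psi(w_\nu Gv))_\nu$ has kernel
$\mc{X}$. Thus the $u_z$ span a finite-dimensional $\mathbf{k}$-space
modulo $\mc{X}$, and by (2) so do the vectors $G(\cdot,z)u(z)$.

For $w\in\mc{X}^\perp$, the functions $(wGu)(\cdot,z)$ therefore lie in
one finite-dimensional space. Since $z$ is an arbitrary sequence, the same
holds termwise with the same dimension. Hence $wGu\in A$.
\end{proof}

\subsection{Absence of torsion}

\begin{proof}[Proof of Lemma~\ref{torsionfree}]
Choose a finitely generated extension $K_0\subset\mathbf{K}$ of
$\mathbf{k}$, and put $A_0=K_0\otimes K_0$. This is a regular noetherian
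domain, and $A$ is free over it. Let $P_0$ be the $A_0$-module generated
by $1$ and the entries of $G$. Take $K_0$ so large that $P_0$ and $P$ have
the same rank. Then $P=P_0\otimes_{A_0}A$. If $P_0/A_0$ is torsion-free,
it embeds in a free module and the lemma follows.

Suppose that it has torsion. Then $P_0$ contains a fraction with a pole
along a prime $\fp\subset A_0$ of height one. We use the subscript $\fp$
for inversion of $A_0\smallsetminus\fp$.

\emph{Step 1: a linear dependence modulo $\fp$.} The free module
$(P_0)_\fp$ has $1\in\fp(P_0)_\fp$. So it has a basis $(G_\nu)$ made of
entries of $G$, and $1=\sum\lambda_\nu G_\nu$ with
$\lambda_\nu\in\fp(A_0)_\fp$. Write
$\partial_zG_\nu=-\tilde c_zG_\nu+R_\nu$ with $R_\nu\in A$.
Differentiating and comparing coefficients, we get
\[
\partial_z\lambda_\nu-\tilde c_z\lambda_\nu
=-\lambda_\nu\sum_\mu\lambda_\mu R_\mu.
\]
Let $\lambda$ be one of the nonzero $\lambda_\nu$. Then
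\begin{equation}\label{logder}
\partial_z\lambda/\lambda-\tilde c_z\in\fp A_\fp.
\end{equation}
Write $\lambda=Q/R$, with $Q=\sum q_l\otimes q_l'$ and
$R=\sum r_l\otimes r_l'$ in $A_0$. The part of \eqref{logder} that comes
from the first factor is
\[
\Xi_z=\frac{\sum\partial_zq_l\otimes q_l'}{Q}
-\frac{\sum\partial_zr_l\otimes r_l'}{R}-c_z\otimes1.
\]
Apply a $K_0$-linear retraction $\mathbf{K}\to K_0$ to the second factor
in \eqref{logder}. We find that, modulo $\fp(\mathbf{K}\otimes K_0)_\fp$,
every $\Xi_z$ lies in the $(1\otimes K_0)$-span of $1$, the
$(q_l\otimes1)/Q$ and the $(r_l\otimes1)/R$. Let $M$ be the number of
these elements. Then any $z_0,\dots,z_M$ admit a nontrivial relation
\begin{equation}\label{dependence}
\sum_\mu(1\otimes f_\mu)\,\Xi_{z_\mu}\in\fp(\mathbf{K}\otimes K_0)_\fp,
\qquad f_\mu\in K_0.
\end{equation}

\emph{Step 2: many points on $\fp$.} Let $s=(s_1,\dots,s_e)$ be a
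transcendence basis of the second factor $K_0$. Since $A_0$ is finite and
free over $K_0\otimes\mathbf{k}(s)$, the ideal $\fp\cap K_0[s]$ is
generated by an irreducible polynomial $\Pi$. This is not proportional to
an element of $\mathbf{k}[s]$, since those are units in $A_0$.

Now work termwise, with $s$ a tuple of indeterminates, and let $L$ be an
algebraic closure of $\kappa(s)$. The polynomial $\Pi\in K[s]$ has an
irreducible factor $\Pi_1$ which is not proportional to an element of
$\kappa[s]$. As $\kappa$ is algebraically closed in $K$, the factor
$\Pi_1$ divides no nonzero element of $\kappa[s]$. So the fraction field
of $K[s]/(\Pi_1)$ is a finite extension of $\kappa(s)$. Its embeddings in
$L$ give distinct nonconstant points $x\colon K\to L$ of $Y_L$. Their sum
is a nonconstant divisor defined over $\bar\kappa(s^{1/p^a})$ for some
$a$. Its class is constant, since a rational variety has no nonconstant
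map to a Jacobian. So the divisor moves in a pencil, and the number of
points is at least the gonality.

Thus we can choose as many sequences $x$ as we like, termwise distinct.
Let $\mathbf{L}$ be the ultraproduct of the fields $L$. Each $x$ gives a
map $K_0[s]\to\mathbf{L}$ which kills $\Pi$. Termwise, some $e-1$ of the
variables remain algebraically independent over $K$, so the kernel is
exactly $(\Pi)$. Since $\mathbf{L}$ is algebraically closed, the map
extends to
\[
x\otimes\iota\colon A_0\to\mathbf{L},\qquad\ker(x\otimes\iota)=\fp,
\]
where $\iota\colon K_0\to\mathbf{L}$ is an embedding over $\mathbf{k}(s)$.
There are only finitely many such $\iota$. We may therefore choose
$x_0,\dots,x_M$, termwise distinct, with the same $\iota$.

Apply $\iota$ to the second factor. Nonzero elements of
$\mathbf{K}\otimes K_0$ become, termwise, nonzero rational functions on
$Y_L$ which are regular at the $x_\nu$. Elements of
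$\fp(\mathbf{K}\otimes K_0)_\fp$ vanish at every $x_\nu$. By
\eqref{dependence}, for any $z_0,\dots,z_M$ there is termwise a nontrivial
$L$-linear combination of the $\Xi_{z_\mu}$ which vanishes at
$x_0,\dots,x_M$.

\emph{Step 3: independence.} Work termwise again. By
Lemma~\ref{schiffer}(2), near $(x,z)=(x_\nu,x_\nu)$ we have
\[
\Xi_z(x)=\frac{(\dot\lambda/\lambda)(x)}{t(x)-t(z)}
+\frac1{(t(x)-t(z))^2}+\frac{\text{regular}}{Q(x)R(x)}.
\]
The function $\dot\lambda/\lambda$ has at most a simple pole at $x_\nu$.
Expand $\Xi_z$ in powers of $t-t(x_\nu)$. Let $\ell_\nu(z)$ be the
coefficient of exponent $-1$ if $\dot\lambda/\lambda$ has a pole there,
and of exponent $0$ if it does not. The rational function $\ell_\nu$ has a
pole at $z=x_\nu$, simple in the first case and double in the second. It
is regular at $x_\mu$ for $\mu\neq\nu$, again by Lemma~\ref{schiffer}(2).
So $\ell_0,\dots,\ell_M$ are linearly independent over $L$. Since
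$Y(\kappa)$ is infinite, we can choose $z_0,\dots,z_M$ with
$\det(\ell_\nu(z_\mu))\neq0$. This contradicts Step 2.
\end{proof}

\section{The cohomology of a generic sheaf}\label{cohsec}

Until the examples, $(Y,S,V)$ is generic and $V$ is absolutely irreducible
of rank $n$. Replacing $V$ by a Frobenius conjugate, we assume that
$h_0=\min_ih_i$. ``Bounded'' means bounded in terms of $n$ alone.

\subsection{Iterates of Frobenius}

Let $\Lambda\subset\wh{\mc{V}}_i$ be constant. Write $H^0(\Lambda)$ for
the space of sections of $E_i|_U$ whose expansions along $S$ lie in
$\Lambda$. Write $B(\Lambda)$ for the space of sections of
$(E_i^\vee\otimes\Omega)|_U$ whose expansions lie in the annihilator
$\Lambda^\perp$. By Serre duality, $B(\Lambda)$ is dual to
$\wh{\mc{V}}_i/(\Lambda+\Gamma(U,E_i))$. These spaces are defined over
$\kappa$, and their formation commutes with extension of scalars.

Adjoin to $\wh E_0$ vectors defined over $k_0$ whose classes form a basis
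of $H^1(E_0)$. Call the result $\Lambda_0$, and put
\[
\Lambda_{i+1}=\wh E_{i+1}+\phi(\Lambda_i),\qquad B_i=B(\Lambda_i).
\]
Each $\Lambda_i$ is constant, $\phi^{-1}(\Lambda_{i+1})=\Lambda_i$, and
$\dim\Lambda_i/\wh E_i=h_0$. Let $d_i$ be the rank of
$\phi^i\colon H^1(E_0)\to H^1(E_i)$. Then
\begin{equation}\label{dims}
\dim H^0(\Lambda_i)=h_0-d_i,\qquad\dim B_i=h_i-d_i.
\end{equation}
We identify forms with vectors by dividing by $dt$, so that
$B_i\subset\mc{V}_i^\vee$.

Below, $Z\subset U(\kappa)$ is a finite set which avoids finitely many
exceptional points. Let $W_Z$ be defined like $B_{i+1}$, but with double
poles without residue allowed on $Z$. If $\mc{E}$ is a bundle of exact
forms, let $\mc{E}_Z$ be obtained by allowing double poles on $Z$.

\begin{lemma}\label{poles}
Let $\mc{E}$ be a bundle whose generic fiber consists of all exact forms
with values in a horizontal subspace $\mc{G}$ of dimension $m$. If $|Z|$
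is large, then $h^0(\mc{E}_Z)=\chi(\mc{E})+m|Z|$.
\end{lemma}

\begin{proof}
The quotient $\mc{E}_Z/\mc{E}$ has length $m|Z|$. A nonzero map
$\mc{E}\to\Omega$ has the form $C\langle\alpha,\cdot\rangle$, with
$\alpha\in\mc{G}^\vee$ and $\nabla\alpha\neq0$. It extends to $\mc{E}_Z$
only if $\nabla\alpha$ vanishes on $Z$. These $\nabla\alpha$ lie in a
finite-dimensional space, so $H^1(\mc{E}_Z)=0$ for large $|Z|$.
\end{proof}

\begin{proposition}\label{spread}
Given $n$ and $c\geq0$, the following holds for all sufficiently large $g$
and all $i\geq0$.
\begin{enumerate}
\item If $\mc{F}\subseteq\mc{V}_i^\vee$ has dimension $m$, then
$\dim(B_i\cap\mc{F})\leq\frac mn\dim B_i+n^3$.
\item If $B_i$ does not span $\mc{V}_i^\vee$ over $k(Y)$, then
$\dim B_i\leq n^3$.
\item If $\mc{G}\subset\mc{V}_{i+1}^\vee$ is horizontal of dimension $m$,
with $0<m<n$, and $|Z|$ is large, then
\[
\dim(W_Z\cap\mc{G})\leq m|Z|+\frac mn\dim B_{i+1}-c.
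\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction, starting from $B_0=0$. Assume (1) for $i$, and write
$\mc{G}=F^*\mc{F}$. The Cartier operator maps $W_Z\cap\mc{G}$ into
$B_i\cap\mc{F}$, with kernel contained in $H^0(\mc{K}_i(\mc{F})_Z)$. By
Lemma~\ref{poles} and Corollary~\ref{slack} (with $c+n^3$ in place of
$c$),
\[
\dim(W_Z\cap\mc{G})\leq m|Z|+\frac mn(h_{i+1}-h_i+\dim B_i)-c.
\]
Since $d_{i+1}\leq d_i$, this gives (3).

The function $\mc{G}\mapsto\dim(B_{i+1}\cap\mc{G})$ on subspaces is
supermodular. Used as a degree, it defines a Harder--Narasimhan filtration
of $\mc{V}_{i+1}^\vee$ with nonnegative slopes. The last slope is zero if
$B_{i+1}$ does not span. So (1) and (2) for $i+1$ will follow if
consecutive slopes differ by at most $n$.

Let $\mc{G}$ be a proper step, of dimension $m$, lying between slopes
$\mu>\mu'$. Suppose that a linear map
$\sigma\colon\mc{G}\to\mc{V}_{i+1}^\vee/\mc{G}$ of rank $l>0$ carries a
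subspace of codimension at most $e$ in $B_{i+1}\cap\mc{G}$ into the image
of $B_{i+1}$. The image of that subspace has dimension at least $l\mu-e$
and at most $l\mu'$. Hence $\mu-\mu'\leq e$.

If $\mc{G}$ were not defined over $\kappa$, a derivation of its field of
definition over $\kappa$ would give such a $\sigma$ with $e=0$. So
$\mc{G}$ is defined over $\kappa$. By \eqref{polar}, $\partial_z$ carries
the forms in $B_{i+1}$ that vanish at $z$ into $B_{i+1}$. If $\mu-\mu'>n$,
it follows that almost all $\partial_z$ preserve $\mc{G}$. Their polar
parts then show that $\mc{G}$ is horizontal. Since $\mu>0$, the space
$B_{i+1}\cap\mc{G}$ spans $\mc{G}$. Applying $\partial_z$ to it for
$z\in Z$, and using \eqref{polar}, we get
\[
\dim(W_Z\cap\mc{G})\geq m|Z|+\dim(B_{i+1}\cap\mc{G})
>m|Z|+\frac mn\dim B_{i+1}.
\]
This contradicts (3).
\end{proof}

\subsection{Construction of a symplectic form}

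\begin{proposition}\label{selfdual}
Let $g$ be sufficiently large in terms of $n$, and let
$\Lambda\subseteq\Lambda_{i+1}$ be constant of codimension at most one.
Let $\alpha\in H^0(\Lambda)$ and $\beta\in B(\Lambda)$ be
$\kappa$-rational, with $\nabla\alpha\neq0$ and $\beta\neq0$. Then $V$ is
symplectic, and the symplectic form carries $\nabla\alpha$ to a constant
multiple of $\beta$. In particular $\dim B(\Lambda)=1$.
\end{proposition}

\begin{proof}
Take coordinates on $\mc{V}_{i+1}$ from the image under $\phi$ of a
$\kappa$-rational basis of $\mc{V}_i$, and dual coordinates on
$\mc{V}_{i+1}^\vee$. All derivations then act coordinatewise. Write
$\nabla\alpha=a\,dt$ and $\beta=b\,dt$.

\emph{Step 1: orthogonality.} The section $\partial_z\alpha$ lies in
$\Lambda$, and its only polar part on $U$ is $a(z)/(t-t(z))$. The residue
theorem for $\langle\partial_z\alpha,\beta\rangle$ gives
$\langle a(z),b(z)\rangle=0$ for almost all $z$. Thus
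\begin{equation}\label{orth}
\langle a,b\rangle=0.
\end{equation}
The same argument shows that $a$ is orthogonal to $B_{i+1}$, so
$\dim B_{i+1}\leq n^3$ by Proposition~\ref{spread}(2). By \eqref{dims},
both $H^0(\Lambda)$ and $B(\Lambda)$ have bounded dimension. Cut $\Lambda$
down by linear conditions defined over $k_0$ until $H^0$ vanishes, and
then adjoin vectors defined over $k_0$ until $B$ vanishes. We get a
constant $\Lambda'$ with $H^0(\Lambda')=B(\Lambda')=0$, such that
$\Lambda\cap\Lambda'$ has bounded codimension in both $\Lambda$ and
$\Lambda'$.

\emph{Step 2: two kernels.} Any polar parts on $U$ are realized by a
unique section lying in $\Lambda'$, or by a unique form lying in
$\Lambda'^\perp$. Apply this after extending scalars to $K$, at the
generic point $y$. We obtain $n\times n$ matrices $H(x,y)$ and $G_2(x,y)$
with polar parts
\[
(t(x)-t(y))^{-1}I\qquad\text{and}\qquad-(t(x)-t(y))^{-2}I
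\]
along the diagonal. As functions of $x$, the columns of $H$ lie in
$\Lambda'$, those of $G_2\,dt$ lie in $\Lambda'^\perp$, and they have no
other poles on $U$. Put $G_1=\partial H/\partial t(x)$. We check the
hypotheses of Proposition~\ref{almostinv}, with bounded $\rho$, for
\[
G=\begin{pmatrix}G_1&0\\0&G_2\end{pmatrix},\qquad
u=\begin{pmatrix}a\\b\end{pmatrix},\qquad w_0=(b^T\ \ a^T).
\]

The function $(\partial_z+c_z(y))(t(x)-t(y))^{-1}$ has no pole along the
diagonal. So the columns of $(\partial_z+c_z(y))H$ lie in $\Lambda'$ and
have on $U$ at most a simple pole, at $x=z$. Such sections form the scalar
extension of a $\kappa$-space of dimension $n$, so the entries have rank
at most $n$. Since $\frac d{dt}\partial_z=(\partial_z+c_z)\frac d{dt}$,
this gives (1) for $G_1$. As $G_2$ has the same polar part as $G_1$, the
matrix $(\partial_z+c_z(x)+c_z(y))G_2$ also has no pole along the
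diagonal. Its columns are forms in $\Lambda'^\perp$ with at most a double
pole, at $z$. So its entries have rank at most $2n$.

Comparing polar parts gives
\[
\partial_z\alpha-H(\cdot,z)a(z)\in H^0(\Lambda+\Lambda'),\qquad
\partial_z\beta-G_2(\cdot,z)b(z)\,dt\in B(\Lambda\cap\Lambda').
\]
Both spaces have bounded dimension, and applying $d/dt$ to the first
relation gives (2). Differentiating \eqref{orth} gives
$w_0(\partial_zu+c_zu)=0$, so (3) follows from (2).

The gonality of $Y$ is large, so Proposition~\ref{almostinv} supplies a
subspace $\mc{X}\subseteq\mc{V}_{i+1}\oplus\mc{V}_{i+1}^\vee$ containing
$u$. For $v\in\mc{X}$ and $w\in\mc{X}^\perp+Kw_0$, the function $wGv$ has
no pole along the diagonal. So $w(x)v(y)$ vanishes there to second order.
Hence $w_0\mc{X}=0$ and $\mc{X}$ is horizontal.

\emph{Step 3: $\mc{X}$ is a graph.} Given vectors $v_z$ in the fibers of
$\mc{X}$ at $z\in Z$, put
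\[
(\tilde a,\tilde b)=\sum_{z\in Z}G(\cdot,z)v_z.
\]
The $v_z$ can be read off from the polar parts. Modulo $\mc{X}$, these
sums lie in a space of bounded dimension. Also
$\Lambda_{i+1}\cap\Lambda'$ has bounded codimension in $\Lambda_{i+1}$ and
in $\Lambda'$. So there is a bounded $c$, independent of $Z$, such that
$c$ linear conditions on $(v_z)$ ensure that
\begin{equation}\label{many}
(\tilde a,\tilde b)\in\mc{X},\qquad
\tilde a\,dt\in H^0((\mc{B}_i)_Z),\qquad\tilde b\,dt\in W_Z.
\end{equation}

Let $\mc{G}$ be either $\mc{X}\cap\mc{V}_{i+1}^\vee$ or the projection of
$\mc{X}$ to $\mc{V}_{i+1}^\vee$. Then \eqref{many} gives
$\dim(W_Z\cap\mc{G})\geq|Z|\dim\mc{G}-c$. (In the first case take the
$v_z$ in $\mc{G}$, so that $\tilde a=0$.) Since $\dim B_{i+1}$ is bounded,
Proposition~\ref{spread}(3) shows that $\mc{G}$ is zero or everything. The
intersection is orthogonal to $a$, so it is zero. The projection contains
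$b$, so it is everything. Thus $\mc{X}$ is the graph of a horizontal
isomorphism
\[
J=F^*J_0\colon\mc{V}_{i+1}\to\mc{V}_{i+1}^\vee,\qquad Ja=b.
\]

\emph{Step 4: $\mc{X}$ is invariant.} Put
$\mc{E}=\mc{B}_i\cap J^{-1}\mc{K}_i$. In \eqref{many} the form
$\tilde b\,dt=J\tilde a\,dt$ is exact, so $\tilde a\,dt$ is a section of
$\mc{E}_Z$. Lemma~\ref{poles} gives $\chi(\mc{E})\geq-c$. By \eqref{chiK},
the colengths of $\mc{E}$ in $\mc{B}_i$ and in $J^{-1}\mc{K}_i$ add up to
at most $2c$.

Let $L_1\subset\mc{V}_i$ be the constant lattice defined at $y\in S$ by
the condition $\phi(v)\,dt_y\in\wh{\mc{B}}_{i,y}$. The same condition,
with any uniformizer, describes $L_1$ at points of $U$. Define
$L_2\subset\mc{V}_i^\vee$ in the same way from $\mc{K}_i$. Then
$L_1\cap J_0^{-1}L_2$ has colength at most $2c$ in $L_1$ and in
$J_0^{-1}L_2$. Shrinking one of $L_1,L_2$ to a constant sublattice of
bounded colength, we may assume that they have equal degrees. By
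Proposition~\ref{stable}(2), $L_1\oplus L_2$ is strongly semistable. The
value of $\tau$ on the graph of $J_0$ is bounded, so this graph is
invariant by Proposition~\ref{stable}(1). Therefore $J$ comes from an
isomorphism of representations $V_{i+1}\to V_{i+1}^\vee$.

The equation $w_0\mc{X}=0$ says that $J+J^T$ kills $a$. By Schur's lemma
$J+J^T=0$. If $p=2$, then $\langle v,Jv\rangle$ is the square of an
invariant linear form. That form is zero, since $V$ is irreducible and
\eqref{orth} forces $n>1$. So $J$ is alternating in every case. By Schur's
lemma again, it is a constant multiple of a form defined over $\mb{F}_q$,
and this form is unique up to scalars.
\end{proof}

\subsection{The Euler characteristic formula}

By \eqref{hi} and \eqref{additive}, the following result completes the
proof of Theorem~\ref{mainthm}.

\begin{theorem}\label{irredthm}
There is a $g_0(n)$ such that, if $g\geq g_0(n)$ and $V$ is generic and
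absolutely irreducible of rank at most $n$, then
\[
-\chi(Y,j_!V)=\min_ih_i-\varepsilon(V).
\]
\end{theorem}

\begin{proof}
The left side is the limit of the nonincreasing sequence $(d_i)$, which
starts at $h_0$. If the sequence is constant, then \eqref{irredbound}
forces $\varepsilon(V)=0$ and we are done.

Suppose that $d_{i+1}<d_i$. The horizontal elements of
$H^0(\Lambda_{i+1})$ form $\phi H^0(\Lambda_i)$. So by \eqref{dims} there
is an $\alpha\in H^0(\Lambda_{i+1})$ with $\nabla\alpha\neq0$, and
$B_{i+1}\neq0$. By Proposition~\ref{selfdual}, $V$ is symplectic and
$B_{i+1}=k\nabla\alpha$. Thus $h_{i+1}-d_{i+1}=1$. Since
$d_{i+1}<d_i\leq h_0\leq h_{i+1}$, we conclude that
\[
d_i=h_0=h_{i+1},\qquad d_{i+1}=h_0-1,\qquad H^0(\Lambda_{i+1})=k\alpha.
\]
This applies at every drop, so there is only one drop and the limit is
$h_0-1$. It remains to show that $\varepsilon(V)=1$.

No proper constant subspace of $\Lambda_{i+1}$ contains $\alpha$.
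Otherwise a constant hyperplane $\Lambda$ would contain it. Then
$H^0(\Lambda)=H^0(\Lambda_{i+1})$, so $\dim B(\Lambda)=2$, contrary to
Proposition~\ref{selfdual}.

Apply this to the constant subspace
$\{\gamma\in\Lambda_{i+1}:\nabla\gamma\in\wh{\mc{K}}_i\}$, which contains
$\alpha$ because $\nabla\alpha\in B_{i+1}$. We get
$\mc{B}_i\subseteq\mc{K}_i$. Then \eqref{chiK} gives
$h_i\leq h_{i+1}=h_0$. So $h_i=h_0$ and $\mc{B}_i=\mc{K}_i$. For odd $p$
this says that every $V_y$ is $i$-balanced. For $p=2$ it says that
$\gamma\mapsto\sum_{y\in S}Q_y(\nabla\gamma)$ is additive on
$\Lambda_{i+1}$. The kernel of this map is a constant subspace, and it
contains $\alpha$ by the residue theorem. So the map is zero, and again
every $V_y$ is $i$-balanced.

Finally $d_i=h_i$, so \eqref{kerphi} gives $h^0(\mc{B}_i)=d_i-d_{i+1}=1$.
By Proposition~\ref{parity}, $\sum_yw_i(V_y)$ is odd. Hence
$\varepsilon(V)=1$.
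\end{proof}

\subsection{Examples}

\begin{example}
Let $Y$ be the generic curve of genus $g\geq g_0(n)$, and let $N$ be lisse
of rank $n$ on all of $Y$. After enlarging $k$, take $S$ to be one generic
point $y$. Each factor has $\fC_i(V_y)=\operatorname{rank}V$ and
$\varepsilon(V)=0$, so $\chi(Y,N)=(1-g)n$. Taking $N=f_*\mb{F}_p$ shows
that \emph{every \'etale cover $f$ of $Y$ of degree $n$ is an ordinary
curve}. The cover need not be Galois, and $p$ may divide the order of its
monodromy group.
\end{example}

\begin{example}
Let $f$ be a function whose poles are the points $y\in S$, with orders
$m_y$ prime to $p$. Let $V$ be the extension of $\mb{F}_p$ by $\mb{F}_p$
defined by $w^p-w=f$. For a suitable basis $v_1,v_2$ of $V$, the lattice
$\wh E_{0,y}$ is spanned by $t_yv_1$ and
$t_y^{\lceil m_y/p\rceil}(v_2+wv_1)$. So for $j_!V$ the bound
\eqref{millerbound} is $2(1-g)-\sum_y(1+\lceil m_y/p\rceil)$. The bound
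\eqref{mainformula} is $2(1-g)-2|S|$, and it is attained whenever $Y$ is
ordinary. The difference can be arbitrarily large.
\end{example}

\begin{example}\label{parityex}
Let $p$ be odd, and let $V$ be absolutely irreducible with monodromy in
$\mathrm{SL}_2(\mb{F}_p)$ and inertia group $\{\pm1\}$ at each point of
$S$. Quaternion covers give such sheaves for every $S$. In a symplectic
basis $v_1,v_2$, the space $\wh{\mc{B}}_{i,y}$ is spanned topologically by
the forms $v_l\,d(t_y^{m/2})$, with $m$ positive, odd and prime to $p$. It
is Lagrangian. Take $e=(t_y^{1/2}v_1,\,t_y^{-1/2}v_2)$. Then
$\delta(\wh{\mc{B}}_{i,y},L_e)$ counts the $m<p^2$, and so equals
$p(p-1)/2$. Also $\fC_i(V_y)=1$.

Thus $\varepsilon(V)=1$ exactly when $p\equiv3\pmod4$ and $|S|$ is odd. In
that case
\[
\chi(Y,j_!V)\geq3-2g-|S|
\]
on every curve, with equality generically for $g\geq g_0(2)$. The value
$2-2g-|S|$ given by \eqref{millerbound} is then never attained.
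\end{example}

\end{document}
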